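\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sot}{\mathbin{\widetilde{\otimes}}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
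\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\hofi}{hofiber}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}

\begin{document}
\title[An Oka principle for algebraic $K$-theory]{Compact operators and algebraic $K$-theory for complex varieties and for duals of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Oka principle for algebraic $K$-theory: with coefficients in a stable $C^*$-algebra, the regular functions on a complex variety may be replaced by the continuous ones. For smooth varieties this holds equivariantly for every reductive group. It follows that the algebraic $K$-theory of a variety tensored with the compact operators is the topological $K$-theory of its space of complex points. We also deduce that if a compact group acts on an equivariantly stable $C^*$-algebra, then the dense subalgebra of finite vectors has the same $K$-theory as the whole algebra.
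\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $L$ be a compact Lie group and $G$ its complexification. A \emph{$G$-algebra} is a complex algebra with a rational action of $G$ by automorphisms, and a \emph{$G$-variety} is a smooth quasi-projective complex scheme with an action of $G$. An element of an $L$-$C^*$-algebra $\fB$ is \emph{finite} if its orbit spans a finite dimensional space. The finite elements form a dense subalgebra $\fB_\fin$, which is a $G$-algebra. We write $\otimes$ for the algebraic tensor product over $\C$ and $\sot$ for the spatial one, and we put
\[
\cK=\cK(\ell^2(\N)),\qquad \cK_L=\cK(L^2(L))\sot\cK .
\]
For a $G$-variety $X$ and a $G$-algebra $B$, let $K^G(X;B)$ be the nonconnective algebraic $K$-theory of equivariant perfect complexes of $\cO_X\otimes B$-modules. If $L$ is trivial and $X=\Spec R$, this is $K(R\otimes B)$. We are interested in coefficients of the form
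\begin{equation}\label{intro:coef}
B=I\otimes(\fA\sot\cK_L)_\fin ,
\end{equation}
where $I$ is a unital $G$-algebra and $\fA$ is an $L$-$C^*$-algebra.

Coefficient rings of this shape, with trivial $L$, were studied by Corti\~nas and Tartaglia \cite{ct}. They proved the Farrell--Jones conjecture with such coefficients for groups $\Gamma$ with the Haagerup property. For separable $\fA$ they deduced an isomorphism
\begin{equation}\label{intro:ct}
K_*((\fA\sot\cK)\rtimes\Gamma)\cong K_*^{\tp}(C^*_\red(\Gamma,\fA)),
\end{equation}
where $\rtimes$ is the algebraic crossed product. For trivial $\Gamma$ this is Karoubi's conjecture, proved by Suslin and Wodzicki \cite{sw}. Thus, after stabilization, an algebra which is far from complete can have topological $K$-theory. We show that the same happens throughout complex algebraic geometry.

Regular functions restrict to continuous functions on each compact $L$-invariant subset $Z\subset X(\C)$. This gives a map
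\begin{equation}\label{intro:rho}
K^G(X;I\otimes(\fA\sot\cK_L)_\fin)\to
\holim_{Z}K^G(\pt;I\otimes C(Z,\fA\sot\cK_L)_\fin).
\end{equation}
If some $Z$ is an equivariant deformation retract of $X(\C)$, the homotopy limit reduces to the term at that $Z$. We prove the following (see Theorem \ref{thm:main}).

\begin{thm}\label{thm:intro}
The map \eqref{intro:rho} is a weak equivalence for every compact Lie group $L$, every unital $G$-algebra $I$, every $L$-$C^*$-algebra $\fA$ and every $G$-variety $X$. If $L$ is trivial, then $X$ may be any quasi-projective complex scheme, smooth or not.
\end{thm}

For $I=\C$, Karoubi's conjecture identifies the target of \eqref{intro:rho}. Write $RK_L^*$ for representable equivariant topological $K$-theory. We obtain a version of Karoubi's conjecture for varieties (see Corollary \ref{cor:main1}).

\begin{cor}\label{cor:intro1}
For $X$ as in Theorem \ref{thm:intro} and all $n\in\Z$,
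\[
K_n^G(X;(\cK_L)_\fin)\cong RK_L^{-n}(X(\C)).
\]
In particular, if $R$ is a finitely generated commutative $\C$-algebra and $X=\Spec R$, then $K_n(R\otimes\cK)\cong RK^{-n}(X(\C))$.
\end{cor}

The isomorphism is integral, and the tensor product is not completed. So every topological $K$-class on a variety becomes algebraic, in a unique way, once compact operators are allowed as entries. With matrix entries this fails for Hodge-theoretic reasons. A concrete consequence is a polynomial form of the Atiyah--J\"anich theorem (Corollary \ref{cor:janich}).

The case $X=G$ gives a statement about arbitrary actions on $C^*$-algebras (see Corollary \ref{cor:main2}).

\begin{cor}\label{cor:intro2}
Let $L$ be any second countable compact group and let $\fA$ be an $L$-$C^*$-algebra. Then
\[
K_*((\fA\sot\cK_L)_\fin)\cong K_*^{\tp}(\fA).
\]
\end{cor}

For abelian $L$, Takai duality identifies the ring on the left with the algebraic crossed product of $C^*(L,\fA)\sot\cK$ by the discrete group $\hat L$, and the corollary is an instance of \eqref{intro:ct}. In general it is the counterpart of \eqref{intro:ct} for the discrete quantum group dual to $L$. The Baum--Connes conjecture for such duals was studied by Meyer and Nest \cite{mn}. Finally, combining Theorem \ref{thm:intro} for finite groups with \cite{ct}, we extend \eqref{intro:ct} to Haagerup groups acting on affine varieties (Corollary \ref{cor:main3}).

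There are several earlier ways to recover topological from algebraic $K$-theory. Thomason \cite{tho85,tho88} takes finite coefficients and inverts the Bott element. Friedlander and Walker \cite{fw}, and Blanc \cite{blanc} for dg categories, first pass to semi-topological $K$-theory and then invert the Bott element. Halpern-Leistner and Pomerleano \cite{hlp} treat quotient stacks in the latter way. Each of these constructions changes the functor, whereas we keep algebraic $K$-theory and change only the ring of coefficients. Algebraic $K$-theory with coefficients in operator ideals was compared with diffeotopy $K$-theory of locally convex algebras by Corti\~nas and Thom \cite{cth}. We know of no earlier identification of $K_*(R\otimes\cK)$ with the topological $K$-theory of a general affine variety.

Our results fall short of a comparison theorem for all the rings \eqref{intro:coef}. The noncommutative factor $I$ appears on both sides of \eqref{intro:rho}, and we do not compute $K_*(I\otimes\cK)$ for arbitrary $I$. Nor do we enlarge the class of discrete groups in \eqref{intro:ct}.

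The paper is arranged as follows. Section \ref{sec:finite} contains two lemmas on finite vectors. In Section \ref{sec:stable} we show that the source of \eqref{intro:rho} is functorial for Kasparov classes in the coefficients. As in \cite{ct}, this rests on excision and on Higson's homotopy invariance theorem. It gives two ways to integrate a class over a projective variety: by the algebraic direct image, or by passing to continuous functions and applying the Dolbeault class. In Section \ref{sec:proj} we prove that they agree, adapting the deformation argument of Baum, Fulton and MacPherson \cite{bfm}. The structure sheaf of the diagonal then provides an inverse to \eqref{intro:rho} for projective $X$. In Section \ref{sec:affine} we prove invariance under equivariant affine bundles. This is not a local matter, since invariant affine covers need not exist. We use that Jouanolou's affine bundle has a continuous equivariant section. In Section \ref{sec:main} we pass to open and to singular varieties, and we prove the corollaries.

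\section{Finite vectors}\label{sec:finite}

\subsection{Flatness}
The group $G$ is linearly reductive. Its rational representations are the same as the unions of finite dimensional continuous representations of $L$, and $\cO(G)=C(L)_\fin$. If $\fB$ is an $L$-$C^*$-algebra, then $\fB_\fin$ is the algebraic direct sum of the isotypic subspaces of $\fB$. Each of these is the image of a natural bounded projection, so $\fB\mapsto\fB_\fin$ is an exact functor. The next lemma is a variant of the factorization argument of \cite{sw}.

\begin{lem}\label{lem:flat}
Let $R$ be a unital $G$-algebra, and let $J$ be either $R\otimes\fB_\fin$ or $(R\otimes\fB_\fin)^G$. If $J$ is an ideal in a unital ring $B$, then $J^2=J$ and $J$ is flat as a left $B$-module. Hence $\Tor^B_n(B/J,B/J)=0$ for $n>0$.
\end{lem}

\begin{proof}
By averaging, $\fB^L$ contains an approximate unit of $\fB$. Thus a finite sum $E$ of isotypic subspaces is a nondegenerate right Banach $\fB^L$-module. Let $x_1,\dots,x_r\in J$. Their coordinates in a basis of $R$ form an element of some $E^s$. By the Cohen--Hewitt theorem, $x_i=y_i'a$ with $y'_i\in R\otimes E$ and $a\in\fB^L$. Writing $a=a'|a|^{1/2}$ in $\fB^L$, we get
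\[
x_i=y_ic^2,\qquad 0\le c\in\fB^L .
\]
If the $x_i$ are invariant, we replace the $y_i$ by their averages. In both cases $y_i,c\in J$, and so $J^2=J$.

Suppose that $\sum z_ix_i=0$ with $z_i\in B$. Then $w=\sum z_iy_i$ lies in $J$ and $wc^2=0$. Each coordinate $b\in\fB$ of $w$ satisfies $(bc)(bc)^*=bc^2b^*=0$, so $wc=0$. Thus $x_i=(y_ic)c$ and $\sum z_i(y_ic)=0$. This is the equational criterion for flatness.
\end{proof}

\subsection{Continuous points of a scheme}
By a \emph{$G$-scheme} we mean a complex scheme with a $G$-action which admits an equivariant quasi-affine morphism to $\bP(W)$, for some finite dimensional representation $W$. We call it \emph{quasi-projective} if this morphism can be chosen to be an immersion. By Sumihiro's theorem, $G$-varieties are quasi-projective in this sense. They need not be connected. For a compact Hausdorff $L$-space $Z$, put
\[
S_Z=\Spec C(Z)_\fin .
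\]

\begin{lem}\label{lem:points}
Let $X$ be a quasi-projective $G$-scheme. Every continuous $L$-equivariant map $\sigma:Z\to X(\C)$ extends uniquely to a morphism $S_Z\to X$. This morphism is $G$-equivariant.
\end{lem}

\begin{proof}
Embed $X$ in $\bP(W)$ and choose an $L$-invariant inner product on $W$. Let $e(z)$ be the orthogonal projection onto the line $\sigma(z)$. The map $e:Z\to\End W$ is equivariant, so its entries lie in $C(Z)_\fin$. It is an idempotent of trace one, and therefore defines a morphism $S_Z\to\bP(W)$. The equations of the closure $\bar X$ vanish on the image of $e$, so this morphism factors through $\bar X$.

Let $f_1,\dots,f_r$ be an orthonormal basis of an invariant space of forms of a single degree whose zero set is $\bar X\setminus X$. Consider the function
\[
h(z)=\sum_i\int_{\|w\|=1}|f_i(e(z)w)|^2\,dw .
\]
It is invariant and positive, hence invertible in $C(Z)_\fin$. It also lies in the ideal generated by the coefficients of the polynomials $w\mapsto f_i(ew)$. So the morphism factors through $X$. Uniqueness and equivariance hold because $X$ is separated, while $Z$ and $L\times Z$ are schematically dense in $S_Z$ and $G\times S_Z$.
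\end{proof}

\section{Equivariant $K$-theory with stable coefficients}\label{sec:stable}

\subsection{Definitions and excision}
Let $X$ be a $G$-scheme. The derived $\infty$-category of quasi-coherent sheaves on $[X/G]$ is compactly generated by the category $\Perf^G(X)$ of perfect complexes \cite{bfn}. For a unital $G$-algebra $B$, let $\Perf^G(X;B)$ be the category of compact $\cO_X\otimes B$-modules on $[X/G]$, and let $K^G(X;B)$ be its nonconnective $K$-theory. We have
\[
\Perf^G(X;B)=\Perf^G(X)\otimes_{\Perf^G(\pt)}\Perf^G(\pt;B).
\]
This tensor product preserves localization sequences and semiorthogonal decompositions. Hence $K^G(-;B)$ inherits the following properties of equivariant $K$-theory (see \cite{kr} for $B=\C$).
\begin{itemize}
\item[(K1)] It is contravariant in $X$, and $K^G_*(X;B)$ is a $K_0^G(X)$-module.
\item[(K2)] It is covariant for projective morphisms of $G$-varieties. The projection formula holds, and so does base change for Tor-independent squares.
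\item[(K3)] If $N$ is an equivariant vector bundle of rank $r$ on $X$, then $\cO,\dots,\cO(r-1)$ induce an equivalence $K^G(X;B)^r\simeq K^G(\bP(N);B)$.
\item[(K4)] It sends equivariant Nisnevich squares to homotopy cartesian squares.
\end{itemize}
From now on we fix a unital $G$-algebra $I$ and an $L$-$C^*$-algebra $\fA$. If $J$ is a nonunital $G$-algebra with unitalization $J^+=J\oplus\C$, we set
\[
K^G(X;I\otimes J)=\hofi\big(K^G(X;I\otimes J^+)\to K^G(X;I)\big).
\]

We shall use Tamme's form \cite{tamme} of the excision theorem of \cite{sw}. It has two parts. First, consider a Milnor square of rings whose surjections $B\to B/J$ satisfy the Tor condition of Lemma \ref{lem:flat}. Then the square of derived module categories is cartesian, and the two surjections induce localizations. Second, $K$-theory sends the compact objects of any such square of categories to a homotopy cartesian square. In particular the rings $J$ of Lemma \ref{lem:flat} are $K$-excisive.

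\begin{lem}\label{lem:exci}
Let $J=\fB_\fin$ be an invariant ideal in a unital $G$-algebra $B$. Then
\[
K^G(X;I\otimes J)\to K^G(X;I\otimes B)\to K^G(X;I\otimes B/J)
\]
is a homotopy fibration sequence.
\end{lem}

\begin{proof}
Tensor the Milnor square formed by $J^+\to\C$ and $B\to B/J$ with $\cO_X\otimes I$. We must check that the resulting square of module categories on $[X/G]$ has the two properties in Tamme's theorem. By flat descent, we may do so after pulling back to affine schemes $\Spec R\to X\to[X/G]$. There they follow from Lemma \ref{lem:flat} applied to $R\otimes I\otimes J$.
\end{proof}

By the lemma and Morita invariance, the corner embedding $J\to M_2(J)$ induces an equivalence on $K^G(X;I\otimes-)$.

\subsection{Kasparov classes and homotopy invariance}
For a $G$-scheme $X$ and a separable $L$-$C^*$-algebra $\fB$, put
\[
\F(X;\fB)=K^G(X;I\otimes(\fB\sot\fA\sot\cK_L)_\fin),\qquad \F(X)=\F(X;\C).
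\]
We write $\F_*$ for the homotopy groups. Properties (K1)--(K4) hold for $\F(-;\fB)$, naturally in $\fB$.

\begin{prop}\label{prop:kk}
The functor $\fB\mapsto\F_n(X;\fB)$ is homotopy invariant and factors uniquely through the Kasparov category $KK^L$. Every natural transformation between two functors which so factor commutes with the action of $KK^L$.
\end{prop}

\begin{proof}
The functor is split exact by Lemma \ref{lem:exci}. Let $\cU=L^2(L)\otimes\ell^2(\N)$. For every nonzero separable unitary representation $\cH$ we have $\cH\otimes\cU\cong\cU$, by Fell's absorption principle. Hence for nonzero $\cH_1$ and $\cH_2$, the embedding
\[
\cK(\cH_1)\sot\cK_L\to\cK(\cH_1\oplus\cH_2)\sot\cK_L
\]
is isomorphic to the corner embedding $\cK_L\to M_2(\cK_L)$. So the functor is equivariantly stable.

Higson's theorem \cite[Theorem 3.2.2]{hig} says that a stable, split exact functor from $C^*$-algebras to abelian groups is homotopy invariant. We apply it to $\fC\mapsto\F_n(X;\fC\sot\fB)$, with $L$ acting trivially on $\fC$, and obtain homotopy invariance. Now $KK^L$ is the universal split exact, equivariantly stable, homotopy invariant functor to an additive category \cite{thomsen,meyer}. This gives the factorization. The last assertion is the same universal property, applied to functors with values in the category of arrows of abelian groups.
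\end{proof}

Let $Y$ be a $G$-scheme and let $\sigma:Z\to X(\C)$ be as in Lemma \ref{lem:points}, with $Z$ metrizable. Put $\fD=\fB\sot\fA\sot\cK_L$. By Lemma \ref{lem:exci} we may compute $\F(Y;C(Z)\sot\fB)$ by means of the unital algebra $C(Z,\fD^+)_\fin$, in which $C(Z)_\fin$ is central. Pulling back along $Y\times S_Z\to Y\times X$ and extending scalars along $C(Z)_\fin\otimes\fD^+_\fin\to C(Z,\fD^+)_\fin$, we obtain
\begin{equation}\label{map:sharp}
\sigma^\sharp:\F(Y\times X;\fB)\to\F(Y;C(Z)\sot\fB).
\end{equation}
This map is natural in $Y$, $\fB$ and $\sigma$. The ring $K_0^G(Y\times S_Z)$ acts on the homotopy groups of the target, and $\sigma^\sharp$ is linear over $K_0^G(Y\times X)$.

In particular, an equivariant vector bundle on $Z$ acts on $\F_*(Y;C(Z)\sot\fB)$ by tensor product. This agrees with the action of its class in $KK^L(C(Z),C(Z))$. Indeed, let $e\in C(Z)\otimes\End W$ be an invariant projection which defines the bundle. The Kasparov class is the homomorphism $C(Z)\to C(Z)\otimes\End(W\oplus\C)$, $f\mapsto fe$, followed by the inverse of the corner embedding. Under Morita equivalence this is tensor product with the image of $e$.

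The next lemma is Rosenberg's argument for $K$-regularity \cite{ros}.

\begin{lem}\label{lem:vector}
If $\pi:V\to X$ is an equivariant vector bundle over a $G$-scheme, then $\pi^*:\F(X)\to\F(V)$ is a weak equivalence.
\end{lem}

\begin{proof}
Let $s$ be the zero section, $m:V\times\bA^1\to V$ the scalar multiplication, and $\sigma:[0,1]\to\bA^1(\C)$ the inclusion. The composites of $\sigma^\sharp m^*:\F_*(V)\to\F_*(V;C[0,1])$ with evaluation at $0$ and at $1$ are $\pi^*s^*$ and the identity. They agree by Proposition \ref{prop:kk}.
\end{proof}

\subsection{The affine case}

\begin{lem}\label{lem:affine}
Let $X=\Spec R$ and $J=(\fB\sot\fA\sot\cK_L)_\fin$. There is a natural weak equivalence $K((R\otimes I\otimes J)^G)\simeq\F(X;\fB)$.
\end{lem}

\begin{proof}
For unital $B$, the modules $V\otimes R\otimes B$, with $V$ a finite dimensional representation, are compact projective generators. Hence
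\[
K^G(X;B)\simeq\colim_VK((\End V\otimes R\otimes B)^G).
\]
Here $V$ runs through an increasing sequence which starts with $\C$ and eventually contains each irreducible representation. By Lemma \ref{lem:flat} and excision, the same formula holds for $B=I\otimes J$. In that case, since $V\otimes\cU\cong\cU$, each transition map is induced by a corner embedding into $2\times2$ matrices, and so is an equivalence.
\end{proof}

\subsection{The topological side}
For a locally compact, second countable Hausdorff $L$-space $S$, put
\[
\T(S)=\holim_{Z\subset S}\F(\pt;C(Z)),
\]
where $Z$ runs over the compact invariant subsets. This is a right Kan extension from compact spaces, so it is contravariant in $S$. For a quasi-projective $G$-scheme we abbreviate $\T(X)=\T(X(\C))$. The maps \eqref{map:sharp} assemble to a natural transformation
\begin{equation}\label{map:rho}
\rho:\F(X)\to\T(X),
\end{equation}
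which is \eqref{intro:rho}. We write $\D(X)$ for its homotopy cofiber.

\begin{prop}\label{prop:top}
The functor $\T$ has the following properties.
\begin{itemize}
\item[i)] It inverts $L$-homotopy equivalences. In particular it inverts equivariant torsors under vector bundles.
\item[ii)] It sends equivariant Nisnevich squares of $G$-varieties, and abstract blow-up squares of quasi-projective $G$-schemes, to homotopy cartesian squares.
\item[iii)] It satisfies the projective bundle formula {\rm(K3)} on $G$-varieties, compatibly with $\rho$.
\end{itemize}
\end{prop}

\begin{proof}
The sets $Z\times[0,1]$ are cofinal in $S\times[0,1]$, so the first assertion of i) follows from Proposition \ref{prop:kk}. A torsor under a vector bundle has a continuous section, which can be made $L$-equivariant by averaging. This gives the second assertion.

By Lemma \ref{lem:exci}, the functor $Z\mapsto\F(\pt;C(Z))$ sends pushouts along closed inclusions to homotopy cartesian squares. The part of an abstract blow-up square lying over a compact subset is such a pushout, and passing to the limit proves ii) for these squares. In the same way we get the Mayer--Vietoris property for an invariant open cover $S=U_1\cup U_2$. Indeed, as $Z_i\subset U_i$ vary, the sets $Z_1\cup Z_2$ and $Z_1\cap Z_2$ are cofinal in $S$ and in $U_1\cap U_2$.

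Now let $f:V\to X$ be \'etale, and an isomorphism over a closed invariant subset $C$. Then $f$ is injective on some analytic open neighborhood $O$ of $f^{-1}(C)$, which we may take to be invariant since $L$ is compact. By Mayer--Vietoris, the homotopy fibers of $\T(X)\to\T(X\setminus C)$ and $\T(V)\to\T(V\setminus f^{-1}C)$ both agree with that of $\T(O)\to\T(O\setminus f^{-1}C)$. This proves ii).

For iii), recall the projective space theorem in equivariant $K$-theory. If $W$ is an $r$-dimensional representation of a compact Lie group $H$, the bundles $\cO,\dots,\cO(r-1)$ define an invertible element of $KK^H(\C^r,C(\bP(W)))$. Its inverse is given by the Dolbeault operator, twisted by the dual basis from Beilinson's resolution of the diagonal. Inducing from $H$ to $L$ gives the formula for bundles over an orbit $L/H$. Homotopy invariance and excision extend it to bundles over finite $L$-CW complexes. These include the compact invariant submanifolds with boundary, which are cofinal in $X(\C)$. Compatibility with $\rho$ holds because on both sides the maps are given by pulling back and tensoring with $\cO(k)$.
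\end{proof}

\section{Projective varieties}\label{sec:proj}

\subsection{A Riemann--Roch theorem}
If $X$ is a projective $G$-variety, we write $C(X)=C(X(\C))$. Taking $\sigma$ to be the identity in \eqref{map:sharp}, we obtain
\[
\rho_X:\F(Y\times X;\fB)\to\F(Y;C(X)\sot\fB).
\]
An equivariant morphism $f:X\to X'$ of projective $G$-varieties is $K$-oriented, so it has a wrong-way class $f_!\in KK^L(C(X),C(X'))$. We use the following classical facts.
\begin{itemize}
\item[(W1)] $\mathrm{id}_!=1$, $(gf)_!=g_!\circ f_!$, and $(\mathrm{id}\times f)_!=1\otimes f_!$.
\item[(W2)] For $v\in K_0^G(X)$, let $[v]\in KK^L(C(X),C(X))$ be multiplication by the underlying topological class. Then $f_!\circ[v]\circ f^*=[f_*v]$.
\end{itemize}
For (W1) see \cite{cs}, and \cite{em} for the equivariant case. Statement (W2) combines the projection formula with the theorem that algebraic and topological direct images of vector bundles agree. The latter is in \cite{ah,bfm}; see \cite{tho88} for the equivariant case.

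Fix a $G$-variety $Y$. Let $p:X\to\pt$ be the structure map of a projective $G$-variety. By Proposition \ref{prop:kk} we may define
\[
\textstyle\int_X=p_!\circ\rho_X:\F_*(Y\times X)\to\F_*(Y;C(X))\to\F_*(Y).
\]
We omit $\mathrm{id}_Y$ from the notation for morphisms. Since $\rho$ commutes with inverse images and with products by vector bundles, (W1) and (W2) give
\begin{equation}\label{eq:proj}
\textstyle\int_X v\cdot f^*\xi=\int_{X'}(f_*v)\cdot\xi
\qquad(v\in K_0^G(X),\ \xi\in\F_*(Y\times X')).
\end{equation}

\begin{prop}\label{prop:rr}
We have $\int_X=p_*$ as maps $\F_*(Y\times X)\to\F_*(Y)$.
\end{prop}

\begin{proof}
By \eqref{eq:proj} with $X'=\pt$, the two maps agree on classes of the form $v\cdot p^*\xi$. By (K3), this proves the proposition for $P=\bP(W)$. In general, choose an equivariant closed embedding $i:X\to P$ of positive codimension. It suffices to show that $\int_Pi_*\xi=\int_X\xi$ for all $\xi\in\F_*(Y\times X)$.

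Let $G$ act trivially on $\bP^1$, and let $M$ be the blow-up of $P\times\bP^1$ along $X\times\{\infty\}$. This is a projective $G$-variety. Its fiber over $0$ is $P$. Its fiber over $\infty$ is the union of $Q=\bP(N\oplus\cO)$, where $N$ is the normal bundle of $i$, and of the blow-up $P'$ of $P$ along $X$. These two divisors meet transversally along $E=\bP(N)$. Both fibers are zero loci of invariant sections of the pullback of $\cO_{\bP^1}(1)$. Hence
\begin{equation}\label{eq:fibers}
[\cO_P]=[\cO_Q]+[\cO_{P'}]-[\cO_E]\quad\text{in }K_0^G(M).
\end{equation}

The strict transform $j:X\times\bP^1\to M$ is a closed embedding disjoint from $P'$. It meets $P$ transversally along $i$, and it meets $Q$ transversally along the zero section $s:X\to Q$. Put $\Xi=j_*\mathrm{pr}_X^*\xi$. By base change, $\Xi$ restricts to $i_*\xi$ on $P$, to $s_*\xi$ on $Q$, and to zero on $P'$ and on $E$. Multiply \eqref{eq:fibers} by $\Xi$, apply $\int_M$, and use \eqref{eq:proj}. The result is
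\[
\textstyle\int_Pi_*\xi=\int_Qs_*\xi .
\]
Let $q:Q\to X$ be the projection. By (K2), $s_*\xi=(s_*1)\cdot q^*\xi$. One more application of \eqref{eq:proj} gives $\int_Qs_*\xi=\int_Xs^*q^*\xi=\int_X\xi$.
\end{proof}

\subsection{The inverse of the comparison map}

\begin{prop}\label{prop:proj}
If $X$ is a projective $G$-variety, then $\D(X)\simeq0$.
\end{prop}

\begin{proof}
Here $\T(X)=\F(\pt;C(X))$. Let $\Delta:X\to X\times X$ be the diagonal, let $p_1,p_2$ be the projections, and put $\delta=\Delta_*1\in K_0^G(X\times X)$. The class $\delta$ acts on $\F_*(X;C(X))$ through its inverse image on $X\times S_{X(\C)}$. Let $\theta$ be the composite
\[
\F_*(\pt;C(X))\xrightarrow{\ p^*\ }\F_*(X;C(X))\xrightarrow{\ \delta\ }\F_*(X;C(X))\xrightarrow{\ p_!\ }\F_*(X).
\]
If $\xi\in\F_*(X)$, then Proposition \ref{prop:rr} with $Y=X$ gives
\[
\theta\rho(\xi)=\textstyle\int_X\delta\cdot p_2^*\xi=(p_1)_*(\delta\cdot p_2^*\xi)=(p_1)_*\Delta_*\xi=\xi .
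\]
Next, the map $\rho_X:\F_*(X;\fB)\to\F_*(\pt;C(X)\sot\fB)$ is natural in $\fB$. By Proposition \ref{prop:kk}, it intertwines $p_!$ with $1\otimes p_!=(p_1)_!$. Also $[\delta]=\Delta_!\circ\Delta^*$ by (W2). Hence for $\eta\in\F_*(\pt;C(X))$ we have
\[
\rho\theta(\eta)=(p_1)_![\delta]\,p_2^*\eta=(p_1)_!\Delta_!\Delta^*p_2^*\eta=\eta .\qedhere
\]
\end{proof}

\section{Affine bundles and purity}\label{sec:affine}

\begin{prop}\label{prop:torsor}
Let $X$ be a $G$-variety and let $f:Y\to X$ be an equivariant torsor under an equivariant vector bundle. Then $f^*:\F(X)\to\F(Y)$ is a weak equivalence.
\end{prop}

\begin{proof}
By functorial resolution of singularities \cite{kollar}, $X$ is the complement of a divisor in a projective $G$-variety $P\subset\bP(W)$. In particular $X\to P$ is an affine morphism. Let $\tilde P\subset\End W$ be the variety of rank one idempotents whose image belongs to $P$. It is affine, and the map $q:\tilde P\to P$ which takes the image is smooth and equivariant; this is Jouanolou's construction. Orthogonal projection, for an $L$-invariant inner product on $W$, gives a continuous $L$-equivariant section $\sigma:P(\C)\to\tilde P(\C)$.

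Let $U$ be either $X$ or $Y$. Put $\tilde U=U\times_P\tilde P$, with projection $q_U:\tilde U\to U$. The graph $\gamma:U\to U\times P$ pulls back along $q$ to a closed embedding $\tilde\gamma:\tilde U\to U\times\tilde P$. With $p:P\to\pt$, let $r_U$ be the composite
\[
\F_*(\tilde U)\xrightarrow{\ \tilde\gamma_*\ }\F_*(U\times\tilde P)\xrightarrow{\ \sigma^\sharp\ }\F_*(U;C(P))\xrightarrow{\ p_!\ }\F_*(U).
\]
By flat base change, the identity $q\sigma=\mathrm{id}$, and Proposition \ref{prop:rr},
\[
r_Uq_U^*=p_!\sigma^\sharp q^*\gamma_*=\textstyle\int_P\gamma_*=p_*\gamma_*=\mathrm{id}.
\]
Let $\tilde f:\tilde Y\to\tilde X$ be the pullback of $f$. Flat base change and Proposition \ref{prop:kk} give $r_Y\tilde f^*=f^*r_X$. So on homotopy groups, $f^*$ is a retract of $\tilde f^*$.

The variety $\tilde X$ is affine over $\tilde P$, hence affine, and $G$ is linearly reductive. Therefore the torsor $\tilde f$ has an equivariant section; that is, it is a vector bundle. By Lemma \ref{lem:vector}, $\tilde f^*$ is an isomorphism, and so is its retract $f^*$.
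\end{proof}

\begin{cor}\label{cor:purity}
Let $C\subset U$ be a closed embedding of $G$-varieties. If $\D(C)\simeq0$, then $\D(U)\to\D(U\setminus C)$ is a weak equivalence.
\end{cor}

\begin{proof}
By (K4) and Propositions \ref{prop:top} and \ref{prop:torsor}, the presheaf $\D$ on $G$-varieties satisfies Nisnevich excision and inverts equivariant affine bundles. Let $N$ be the normal bundle of $C$. For any presheaf with these two properties, the equivariant purity theorem of Hoyois \cite[Theorem 3.23]{hoy} gives an equivalence
\[
\hofi(\D(U)\to\D(U\setminus C))\simeq\hofi(\D(N)\to\D(N\setminus C)).
\]
The complement of the zero section in $\bP(N\oplus\cO)$ is a line bundle over $\bP(N)$. So by excision, the right hand side is the homotopy fiber of $\D(\bP(N\oplus\cO))\to\D(\bP(N))$. Decomposing $C$, we may assume that $N$ has constant rank. Then both of these spectra are finite sums of copies of $\D(C)$, by (K3) and Proposition \ref{prop:top} iii).
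\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}\label{thm:main}
Let $L$ be a compact Lie group with complexification $G$, let $I$ be a unital $G$-algebra, and let $\fA$ be an $L$-$C^*$-algebra. Then the map \eqref{map:rho} is a weak equivalence for every $G$-variety $X$. If $L$ is trivial, it is a weak equivalence for every quasi-projective complex scheme.
\end{thm}

\begin{proof}
We show that $\D(X)\simeq0$ by induction on $\dim X$. The empty scheme is trivial. Let $X$ be a $G$-variety, and embed it as a dense open subset of a projective $G$-variety $P$. Let $B_0=P\setminus X$, and let $B_{k+1}$ be the singular locus of $B_k$, all with the reduced structure. Then $B_k\setminus B_{k+1}$ is a $G$-variety of smaller dimension than $X$, and it is closed in $P\setminus B_{k+1}$. By induction and Corollary \ref{cor:purity},
\[
\D(P\setminus B_{k+1})\simeq\D(P\setminus B_k).
\]
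Since $B_k$ is empty for large $k$, we get $\D(X)\simeq\D(P)$. This vanishes by Proposition \ref{prop:proj}.

Now let $L$ be trivial, and put $J=\fA\sot\cK$. By Lemma \ref{lem:vector}, $\F$ is $\bA^1$-invariant. Hence it can be computed with homotopy $K$-theory:
\[
\F(X)\simeq\hofi\big(KH(\Perf(X)\otimes I\otimes J^+)\to KH(\Perf(X)\otimes I)\big).
\]
Land and Tamme \cite{lt} prove that $KH$ is truncating, meaning that its value on a connective dg algebra depends only on $H_0$. They also prove that truncating invariants of $\C$-linear categories are nil-invariant and send abstract blow-up squares to homotopy cartesian squares. For a unital $\C$-algebra $B$, the invariant $KH(-\otimes B)$ is again truncating. So $\F$ has both properties, and so does $\D$, by Proposition \ref{prop:top} ii).

We may therefore assume that $X$ is reduced. Choose a projective resolution $X'\to X$ which is an isomorphism outside a nowhere dense closed subset $C$, whose preimage $C'$ is also nowhere dense. Then $\D(X')\simeq0$ by the smooth case, and $\D(C)\simeq\D(C')\simeq0$ by induction. Hence $\D(X)\simeq0$.
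\end{proof}

The Suslin--Wodzicki theorem \cite[Theorem 10.9]{sw} says that $K(\fC)\to K^{\tp}(\fC)$ is a weak equivalence for every stable $C^*$-algebra $\fC$. Moreover $(\fB\sot\cK_L)^L\cong C^*(L,\fB)\sot\cK$ for every $L$-$C^*$-algebra $\fB$. Hence for $I=\C$, Lemma \ref{lem:affine} gives
\begin{equation}\label{eq:point}
\F(\pt;C(Z))\simeq K^{\tp}(C^*(L,C(Z,\fA))).
\end{equation}

\begin{cor}\label{cor:main1}
For $X$ as in Theorem \ref{thm:main} there is a natural weak equivalence
\[
K^G(X;(\fA\sot\cK_L)_\fin)\simeq\holim_{Z\subset X(\C)}K^{\tp}(C^*(L,C(Z,\fA))).
\]
In particular $K^G_n(X;(\cK_L)_\fin)\cong RK_L^{-n}(X(\C))$ for all $n\in\Z$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:main} with \eqref{eq:point}. For $\fA=\C$, the Green--Julg theorem identifies \eqref{eq:point} with the equivariant $K$-theory of $Z$. The homotopy limit of these spectra over the compact invariant subsets is representable $K$-theory.
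\end{proof}

Let $\cB$ be the algebra of bounded operators on $\ell^2(\N)$, and let $X=\Spec R$ be of finite type over $\C$. Call $T\in R\otimes\cB$ a \emph{polynomial Fredholm family} if it is invertible modulo $R\otimes\cK$.

\begin{cor}\label{cor:janich}
The index of families is an isomorphism
\[
K_1(R\otimes(\cB/\cK))\cong RK^0(X(\C)).
\]
In particular, every class in $RK^0(X(\C))$ is the index of a polynomial Fredholm family.
\end{cor}

\begin{proof}
The ring $R\otimes\cB$ has trivial $K$-theory, by the Eilenberg swindle in $\cB$. So the boundary map $K_1(R\otimes(\cB/\cK))\to K_0(R\otimes\cK)$ is an isomorphism. By naturality of boundary maps, its composite with the isomorphism of Corollary \ref{cor:main1} is the index. For the last assertion, use $M_n(\cB)\cong\cB$.
\end{proof}

\begin{cor}\label{cor:main2}
Let $L$ be a second countable compact group, let $\fA$ be an $L$-$C^*$-algebra, and put $\fB=\fA\sot\cK_L$. Then the inclusion $\fB_\fin\subset\fB$ induces a weak equivalence $K(\fB_\fin)\simeq K^{\tp}(\fB)\simeq K^{\tp}(\fA)$.
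\end{cor}

\begin{proof}
Assume first that $L$ is a Lie group. Take $I=\C$ and $X=G$, with the action by left translation. By polar decomposition, $L$ is an equivariant deformation retract of $G$. Theorem \ref{thm:main}, Proposition \ref{prop:top} i) and Lemma \ref{lem:affine} show that
\[
(\cO(G)\otimes\fB_\fin)^G\to C(L,\fB)^L
\]
induces an equivalence in algebraic $K$-theory. Evaluation at the identity element identifies this homomorphism with the inclusion $\fB_\fin\subset\fB$. Since $\fB$ is stable, $K(\fB)\simeq K^{\tp}(\fB)$.

In general, let $N$ run over the closed normal subgroups for which $L/N$ is a Lie group. We have $\fB\cong\fB\sot\cK_{L/N}$, and so $\fB^N\cong\fB^N\sot\cK_{L/N}$. By the first case, $K((\fB^N)_\fin)\simeq K^{\tp}(\fB^N)$. Now $\fB_\fin$ is the filtering union of the rings $(\fB^N)_\fin$, and $\fB$ is the closure of the union of the $\fB^N$. The result follows from the continuity of $K$ and of $K^{\tp}$.
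\end{proof}

\begin{cor}\label{cor:main3}
Let $\Gamma$ be a countable group with the Haagerup property and let $\fA$ be a separable $\Gamma$-$C^*$-algebra. Let $R$ be a commutative unital $\Gamma$-ring such that $X=\Spec(R\otimes_\Z\C)$ is smooth and of finite type over $\C$. Let $Z\subset X(\C)$ be a compact invariant subset whose inclusion is an $H$-homotopy equivalence for every finite subgroup $H\subset\Gamma$. Then
\[
K_*((R\otimes_\Z(\fA\sot\cK))\rtimes\Gamma)\cong K^{\tp}_*(C^*_\red(\Gamma,C(Z,\fA))).
\]
\end{cor}

\begin{proof}
Restriction to $Z$ is a homomorphism of $K$-excisive $\Gamma$-rings
\[
\phi:R\otimes_\Z(\fA\sot\cK)\to C(Z,\fA)\sot\cK .
\]
If $H$ is finite and $E$ is an $H$-algebra, then $E\rtimes H\cong(\End(\C[H])\otimes E)^H$. So Theorem \ref{thm:main} for $L=G=H$, together with Proposition \ref{prop:top} i) and Lemma \ref{lem:affine}, shows that $K(\phi\rtimes H)$ is a weak equivalence. Hence $\phi$ induces an equivalence between the sources of the assembly maps for the family of finite subgroups.

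By the main theorem of \cite{ct}, this assembly map is an equivalence whenever the coefficients are the tensor product over $\Z$ of a $K$-excisive $\Gamma$-ring with $\fC\sot\cK$, for a $\Gamma$-$C^*$-algebra $\fC$. That covers both the source and the target of $\phi$. Thus $K(\phi\rtimes\Gamma)$ is a weak equivalence, and we conclude by applying \eqref{intro:ct} to $C(Z,\fA)$.
\end{proof}

\begin{ex}
Let $R=\Q[x,y,z]/(x^2+y^2+z^2-1)$ and let $\Gamma\subset SO_3(\Q)$ be a free subgroup. The complex quadric retracts equivariantly onto the real sphere $S^2$. Hence
\[
K_*((R\otimes_\Z\cK)\rtimes\Gamma)\cong K^{\tp}_*(C^*_\red(\Gamma,C(S^2))).
\]
\end{ex}

\end{document}
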